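# Quillen's conjecture on the cotangent complex for normal rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quillen conjectured that if the cotangent complex of a finite type homomorphism $R\to S$ of noetherian rings has finite flat dimension, then that dimension is at most two. This was recently proved in positive residue characteristic. We prove it in characteristic zero when $S$ is normal and $R$ is arbitrary. More precisely, a finite flat dimension greater than two must be even and must be attained in codimension at most one. With no normality assumption, we also prove that in characteristic zero a local surjection with perfect cotangent complex is quasi-Gorenstein.

## 1. Introduction

Shaul [Sh] characterizes smoothness of a flat map of DG-rings by perfection of its derived diagonal. A basic question behind such results is what finiteness conditions on the diagonal force when nothing is assumed about flatness. For the first-order part of the diagonal, the cotangent complex, Quillen conjectured the answer in 1970.

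Let $R\to S$ be a homomorphism of commutative noetherian rings, essentially of finite type. Write $L_{S/R}$ for its cotangent complex and $D_n(S|R;-)$ for André–Quillen homology. For a prime $\mathfrak q$ of $S$ put
$$
a(\mathfrak q)=\operatorname{pd}_{S_{\mathfrak q}}(L_{S/R})_{\mathfrak q}=\sup\{n: D_n(S|R;k(\mathfrak q))\neq0\}.
$$
The flat dimension of $L_{S/R}$ is the supremum of the numbers $a(\mathfrak q)$.

**Conjecture** (Quillen [Q, 5.6]). *If $L_{S/R}$ has finite flat dimension, then its flat dimension is at most $2$.*

Maps satisfying the conclusion are called *quasi-complete intersections* [AHS].

### Previous results

The conjecture is known in the following cases.

- $S$ has finite flat dimension over $R$. This is due to Avramov–Halperin [AH] in characteristic zero and to Avramov [A2] in general. Briggs–Iyengar [BI] strengthened it.
- $R$ or $S$ is locally a complete intersection [A2].
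- $S$ is an algebra retract of $R$ [AI].
- $S$ is a quotient of $R$ of finite complete intersection dimension [So].
- The residue characteristic is positive. This is a 2026 theorem of Schürg [Sc], building on Turner [T]. As explained in [Sc], Liu independently extended Schürg's characteristic-two argument to odd primes.

The last proof uses homotopy operations that exist only in positive characteristic. In characteristic zero, I know of no earlier result that covers all normal rings $S$, or that excludes any of the values $3,4,5,\dots$ in general.

### New results

**Theorem A.** *Suppose that $k(\mathfrak q)$ has characteristic zero and $3\le a(\mathfrak q)<\infty$. Then:*

1. *$a(\mathfrak q)$ is even;*
2. *$a(\mathfrak p)=a(\mathfrak q)$ for some prime $\mathfrak p\subseteq\mathfrak q$ of height at most one.*

**Theorem B.** *Quillen's conjecture holds whenever $S$ is a normal ring containing $\mathbb Q$.*

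*More generally, it holds if $S\supseteq\mathbb Q$ and each prime $\mathfrak p$ of $S$ of height at most one satisfies one of the following: $S_{\mathfrak p}$ is a complete intersection; $R_{\mathfrak p\cap R}$ is a complete intersection; $S_{\mathfrak p}$ has finite flat dimension over $R$.*

Together with [Sc], this proves the conjecture for all normal $S$, in every characteristic.

The next two theorems need no hypothesis on singularities.

**Theorem C.** *Let $R\to S$ be a surjection of noetherian local rings with residue field $k$ of characteristic zero. Suppose that $L_{S/R}$ has finite projective dimension. Then*
$$
\operatorname{RHom}_R(S,R)\simeq\Sigma^{-g}S,\qquad g=\operatorname{depth}R-\operatorname{depth}S .
$$
*Consequently $\operatorname{Ext}_R^{i+g}(k,R)\cong\operatorname{Ext}^i_S(k,S)$ for all $i$, and $R$ is Gorenstein if and only if $S$ is.*

Thus the map is quasi-Gorenstein in the sense of [AF]. This was known for quasi-complete intersections [GS, AHS], so it is a prediction of Quillen's conjecture.

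For a local ring $R$ with residue field $k$, put
$$
\operatorname{def}R=\dim_k D_2(k|R;k)-\dim_k D_1(k|R;k)+\operatorname{depth}R .
$$
If $\widehat R=Q/\mathfrak a$ is a minimal Cohen presentation, this is the minimal number of generators of $\mathfrak a$ minus $\operatorname{pd}_Q\widehat R$.

**Theorem D.** *Under the hypotheses of Theorem C:*

1. *$\operatorname{def}R\le\operatorname{def}S$, and equality implies $\operatorname{pd}_SL_{S/R}\le2$.*
2. *If $\operatorname{pd}_SL_{S/R}\le7$ and $a(\mathfrak p)\le2$ for some prime $\mathfrak p$, then $\operatorname{pd}_SL_{S/R}\le2$. Such a prime exists if $S$ is reduced.*

I do not prove the whole conjecture. Theorem A reduces it to local rings $S$ of dimension zero or one, and that case remains open.

### Methods

Theorem A comes from grading a truncated minimal model modulo an even integer $N$. We construct a point of the model that respects this grading and does not vanish on a certain cycle of degree $N$. This contradicts minimality. The point comes from a cyclically graded version of Mathew's residue fields for rational $E_\infty$-rings [M], which we prove directly following his strategy.

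Theorem C is proved one variable at a time. Each even variable gives an action of the Weyl algebra, and we apply either Kashiwara's lemma or a residue pairing. The resulting formula (5.2) is an analogue of the formal dimension formula for Gorenstein spaces [FHT].

## 2. Preliminaries

All dg algebras are graded-commutative and contain $\mathbb Q$, and differentials have degree $-1$. Gradings are by $\mathbb Z$, or by $\mathbb Z/N$ with $N$ even.

We write $A[x]$ for the extension of $A$ by a free variable whose differential is a cycle of $A$. If $x$ is odd, $A[x]$ is the cone of multiplication by $dx$. If $x$ is even, there is an exact sequence of dg $A$-modules
$$
0\to A\to A[x]\xrightarrow{\ \partial/\partial x\ }\Sigma^{|x|}A[x]\to0. \tag{2.1}
$$

An extension built by successively adjoining variables is *semifree*. Maps out of a semifree extension lift along surjective quasi-isomorphisms, one variable at a time. An algebra freely generated over a field by pairs $v,dv$ has that field as its homology; we call it *contractible*.

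To study $a(\mathfrak q)$, write $S$ as a quotient of an essentially smooth $R$-algebra and localize. This does not change $D_n$ for $n\ge2$. We may therefore work in the following setting.

**Setting.** $(R,\mathfrak m,k)$ is a noetherian local ring with $\operatorname{char}k=0$, and $S=R/I$ with $I\subseteq\mathfrak m$. The numbers $e_n=\dim_kD_n(S|R;k)$ vanish for $n\gg0$.

We use three standard facts.

**(F1)** If $R[X]\to S$ is a semifree resolution with variables in positive degrees, then $L_{S/R}$ is represented by $S\otimes_{R[X]}\Omega_{R[X]/R}$. This is a complex of free $S$-modules with basis $X$ [Q, §9].

**(F2)** There is a *minimal model*: such a resolution with $dX\subseteq\mathfrak mR[X]+(X)^2$ [A1, §7.2]. By (F1), its set $X_n$ of variables of degree $n$ has $e_n$ elements. In our setting $X$ is therefore finite.

**(F3)** There is a semifree resolution $R[Y]\to k$, with variables in positive degrees, such that $dY\subseteq\mathfrak mR[Y]$. This is the theorem of Gulliksen and Schoeller [A1, 6.3.5].

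Throughout, $G=R[X]$ is a minimal model of $S$.

## 3. Residue fields of cyclically graded algebras

In this section $k$ is algebraically closed of characteristic zero, and $N\ge2$ is even. Dg algebras are $\mathbb Z/N$-graded $k$-algebras, with $k$ in degree zero. We write $H_{\rm ev}$ for the even part of homology.

**Proposition 3.1.** *Suppose that $H_{\rm ev}(A)$ is noetherian and $H(A)$ is a finite module over it. Let $\lambda:H(A)\to k$ be a graded $k$-algebra homomorphism. Then there is a dg algebra map $A\to C$ with $H(C)=k$ that induces $\lambda$.*

*Proof.* Put $\mathfrak M=H_{\rm ev}(A)\cap\ker\lambda$. Choose homogeneous even cycles $z_1,\dots,z_r$ whose classes generate $\mathfrak M$, and set
$$
A_1=A[y_1,\dots,y_r],\qquad dy_i=z_i .
$$
Then $H(A_1)$ is a finite $H_{\rm ev}(A)$-module killed by $\mathfrak M$, so it is finite-dimensional. It is nonzero, by Nakayama's lemma at $\mathfrak M$ applied to each of the $r$ successive cones.

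**Step 1. The only idempotents of $H_{\rm ev}(A_1)$ are $0$ and $1$.**

First let $A''\to A'$ be a surjection of dg algebras with square-zero kernel $J$. The connecting map $\partial:H_{\rm ev}(A')\to H(J)$ is a derivation. An idempotent $e$ therefore satisfies $(1-2e)\partial e=0$, so $\partial e=0$. Thus $e$ comes from $H_{\rm ev}(A'')$. The kernel of $H(A'')\to H(A')$ has square zero, so $e$ lifts to an idempotent.

Now set
$$
A_\infty=A[Z_1,\dots,Z_r,y_1,\dots,y_r],\qquad dZ_i=0,\quad dy_i=z_i-Z_i,
$$
and $A_n=A_\infty/(Z_1^n,\dots,Z_r^n)$. For $n=1$ this is the algebra defined above. The map $A\to A_\infty$ is a quasi-isomorphism, and $Z_i$ acts on homology as $z_i$. The surjection $A_n\to A_1$ has nilpotent kernel. Hence every idempotent of $H_{\rm ev}(A_1)$ comes from $H(A_n)$, for every $n$.

The Koszul complex of $Z_1^n,\dots,Z_r^n$ on $A_\infty$ is quasi-isomorphic to $A_n$, compatibly in $n$. Its finite filtration by exterior degree gives a spectral sequence
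$$
E^2_p(n)=H_p(z_1^n,\dots,z_r^n;H(A))\Longrightarrow H(A_n),\qquad 0\le p\le r.
$$
Koszul homology of a noetherian module is pro-zero in positive degrees [SGA2, II, Lemme 9]. That is, for each $n$ there is an $n'$ such that $E_p^2(n')\to E_p^2(n)$ vanishes for all $p>0$.

Such a transition map sends filtration $p$ into filtration $p-1$, for every $p>0$. Composing $r$ of them shows that, for large $n$, the image of $H(A_n)$ in $H(A_1)$ lies in filtration zero, which is the image of $H(A)$. The image of $H_{\rm ev}(A)$ is $k$. This proves Step 1.

**Step 2. Reduction to $H_{\rm ev}(A)=k$.**

By Step 1, $H_{\rm ev}(A_1)$ is local with residue field $k$. Odd elements are nilpotent, so there is a unique $k$-algebra map $H(A_1)\to k$. By uniqueness it is invariant under $h\mapsto\zeta^{|h|}h$, for every $N$-th root of unity $\zeta$. Hence it is graded.

Thus $A_1$ satisfies the hypotheses of the proposition, and we can repeat the construction. At each stage the image of the preceding even homology is exactly $k$. The union of the resulting sequence of algebras therefore has even homology $k$.

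**Step 3. Removing odd homology.**

Suppose $H_{\rm ev}(A)=k$. Let $z$ be a homogeneous odd cycle with nonzero class, and adjoin $x$ with $dx=z$. We claim that $H_{\rm ev}(A[x])=k$.

Let $h=\sum_{j\le l}h_jx^j$ be an even cycle with $l\ge1$. Its leading coefficient $h_l$ is an even cycle of $A$. After subtracting a boundary $d(bx^l)$, we may assume $h_l\in k$. The equation $dh_{l-1}+lh_lz=0$ then forces $h_l=0$. By induction on $l$, the cycle $h$ is homologous to a constant. Also $H(A[x])\ne0$ by (2.1). This proves the claim.

The condition $H_{\rm ev}=k$ is preserved by increasing unions. Well-order the homogeneous odd classes, and kill each one that is still nonzero when its turn comes. Repeat this procedure countably many times. The union $C$ has $H(C)=k$.

The map from the original $H(A)$ to $H(C)$ kills $\mathfrak M$ and all odd classes, so it is $\lambda$. ∎

**Lemma 3.2.** *Let $(R,\mathfrak m)$ be a noetherian local $k$-algebra with residue field $k$. Let $C$ be a $\mathbb Z/N$-graded dg $R$-algebra with $H(C)=k$. Then $R\to C$ extends to the resolution $R[Y]$ of* (F3).

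*Proof.* We extend by induction on the integer degree $n$ of a variable $y$. It suffices to show that $z=dy$ maps to zero in $H(C)=k$. This is clear if $z$ is odd. It is also clear if $n=1$, since then $z\in\mathfrak m$.

Otherwise $z$ is an even cycle of $A=R[Y_{<n}]$, and it suffices to show that its class is nilpotent. Let $t_1,\dots,t_s$ generate $\mathfrak m$. They are boundaries in $A$. Since $z\in\mathfrak mA$, they generate the unit ideal in $A'=A[z^{-1}]$. The finite Čech complex
$$
0\to A'\to\bigoplus_iA'[t_i^{-1}]\to\bigoplus_{i<j}A'[(t_it_j)^{-1}]\to\cdots
$$
is therefore exact. Every summand after $A'$ is acyclic, since it contains an invertible boundary. Hence $H(A)[z^{-1}]=H(A')=0$. ∎

## 4. Proofs of Theorems A and B

The main step is the following statement about the last two terms of the cotangent complex.

**Theorem 4.1.** *In the Setting, let $N\ge2$ be even and suppose that $e_n=0$ for $n>N+2$. If $D_{N+2}(S|R;k(\mathfrak p))=0$ for some prime $\mathfrak p$ of $S$, then $e_{N+1}=e_{N+2}$.*

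*Proof.* Flat local base change preserves the numbers $e_n$. By faithful flatness it also preserves the existence of $\mathfrak p$. We may thus assume that $R$ is complete and $k$ is algebraically closed. Fix a coefficient field $k\subseteq R$.

By (F1), the hypothesis says that the differential
$$
k(\mathfrak p)X_{N+2}\to k(\mathfrak p)X_{N+1}
$$
is injective. Hence $c=e_{N+1}-e_{N+2}\ge0$. Suppose that $c>0$, and put
$$
B=R[X_{\le N}],\qquad X_{N+1}=\{y_1,\dots,y_r\},\qquad u_i=dy_i\in B_N .
$$
Let $R[U]=R[U_1,\dots,U_r]$ act on $H(B)$ through the classes of the $u_i$.

**Step 1. $H(B)$ is a finite $R[U]$-module.**

The algebra $G$ has bounded homology and is obtained from $B[y_1,\dots,y_r]$ by adjoining finitely many even variables. By (2.1), $B[y_1,\dots,y_r]$ also has bounded homology. This homology is therefore finite over $R$.

Now remove the $y_i$ one at a time. For $A=B[y_1,\dots,y_{i-1}]$, the quotient $H(A)/u_iH(A)$ embeds in $H(A[y_i])$. If the latter is finite over $R[U]$, then so is $H(A)$, by the graded Nakayama lemma.

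**Step 2. For $j\ge0$, the module $H_j(B)_{\mathfrak p}$ is nonzero exactly when $N$ divides $j$.**

For $x\in X_{N+2}$ we have $dx\in RX_{N+1}\oplus B_{N+1}$. After localizing at $\mathfrak p$, the components of these elements in $RX_{N+1}$ form part of a basis. Renumber so that $y_1,\dots,y_c$ complete this basis.

Then $G_{\mathfrak p}$ is the tensor product of $B_{\mathfrak p}[y_1,\dots,y_c]$ with the contractible $\mathbb Q$-algebra on the pairs $x,dx$. Thus
$$
H(B_{\mathfrak p}[y_1,\dots,y_c])=S_{\mathfrak p}.
$$

Again remove one variable at a time, using the exact sequences
$$
H_{j+1}(A[y_i])\to H_{j-N}(A)\xrightarrow{u_i}H_j(A)\to H_j(A[y_i]).
$$
Suppose that $H(A[y_i])$ lies in degrees divisible by $N$. If $N\nmid j$, the middle map is surjective, so $H_j(A)=0$ by induction on $j$. If $N\mid j$, the middle map is injective.

Consequently $H(B)_{\mathfrak p}$ lies in degrees divisible by $N$. Since $c>0$, the class $u_1$ acts injectively on it. This proves Step 2.

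**Step 3. A point of $H(B)$.**

Let $E$ be the quotient of $H(B)$ by the ideal generated by all homogeneous elements of degree not divisible by $N$. By Step 2, $E_{\mathfrak p}=H(B)_{\mathfrak p}$. Hence each $E_{jN}$ with $j\ge0$ is a nonzero finite $R$-module.

By Nakayama's lemma, $E/\mathfrak mE$ is infinite-dimensional over $k$. By Step 1 it is finite over $k[U]$. Some $u=u_i$ is therefore not nilpotent in it. The Nullstellensatz gives a $k$-algebra homomorphism
$$
\lambda:H(B)\to E/\mathfrak mE\to k,\qquad\lambda(u)\ne0 .
$$
This homomorphism respects degrees modulo $N$.

**Step 4. The contradiction.**

Regard $B$ as $\mathbb Z/N$-graded. By Step 1, Proposition 3.1 applies. It gives a map $B\to C$ that induces $\lambda$, with $H(C)=k$. Lemma 3.2 extends this to a map $B\otimes_RR[Y]\to C$.

Put $F=B\otimes_Rk=k[X_{\le N}]$. The projection $B\otimes_RR[Y]\to F$ is a surjective quasi-isomorphism. It has a section because $F$ is semifree over $k$. We obtain a map $F\to C$ that sends the class of the image $\bar u$ of $u$ to $\lambda(u)$.

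Let $C'$ be the contractible $k$-algebra with one pair $v,dv$ for each homogeneous element of $C$. The evident map $C'\to C$ is a surjective quasi-isomorphism. Lift $F\to C$ to $C'$, and compose with the augmentation $C'\to k$. The result is a map of $\mathbb Z/N$-graded dg algebras
$$
\psi:F\to k,\qquad\psi(\bar u)=\lambda(u)\neq0 .
$$

By minimality, $\bar u\in(X)^2$. Since $\bar u$ has integer degree $N$, it is a sum of products of variables of degrees between $1$ and $N-1$. The map $\psi$ kills all these variables, because it preserves degrees modulo $N$. Hence $\psi(\bar u)=0$, a contradiction. ∎

**Proof of Theorem A.** Reduce to the Setting, with $\mathfrak q$ the maximal ideal, and put $n=a(\mathfrak q)$.

If $n$ is odd, apply Theorem 4.1 with $N=n-1$ and $\mathfrak p=\mathfrak q$. It gives $e_n=e_{n+1}=0$, which is impossible. This proves (1).

Thus $n=N+2$ with $N\ge2$ even. The set
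$$
W=\{\mathfrak p:a(\mathfrak p)=n\}
$$
consists of the primes at which the last differential $S^{e_n}\to S^{e_{n-1}}$ of $L_{S/R}$ is not injective over the residue field. It contains $\mathfrak q$.

If $W=\operatorname{Spec}S$, it contains a prime of height zero. Otherwise Theorem 4.1 gives $e_{n-1}=e_n$, so $W$ is the zero set of a single determinant. By Krull's principal ideal theorem, it contains a prime of height at most one. ∎

**Proof of Theorem B.** By Theorem A it suffices to show that $a(\mathfrak p)\le2$ when $\mathfrak p$ has height at most one. In each of the three listed cases this is a theorem of Avramov [A2], recalled in the introduction. If $S$ is normal, then $S_{\mathfrak p}$ is regular at these primes. ∎

The argument is local at $\mathfrak q$. For a normal ring $S$ not containing $\mathbb Q$, it gives $a(\mathfrak q)\le2$ at the primes of residue characteristic zero. The main theorem of [Sc] gives the same bound at all other primes.

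**Remark 4.2.** If $S$ is excellent and normal, the finite type hypothesis can be dropped. At a prime $\mathfrak q$, take a Cohen factorization $R_{\mathfrak q\cap R}\to R'\to\widehat{S_{\mathfrak q}}$. The second map is a surjection onto a normal ring. By [A2, Lemma 1.7], it has the same André–Quillen homology as $R\to S$, with coefficients in $k(\mathfrak q)$, in degrees at least two.

## 5. Proof of Theorem C

The assertions of Theorem C can be checked after completion. We therefore work in the Setting with $R$ complete. Order $X$ by nondecreasing degree. Fix a semifree resolution $\epsilon:P\to k$ of dg $G$-algebras, with variables in positive degrees.

Let $x\in X$ have degree $n$. Let $B$ be the subalgebra generated over $R$ by the preceding variables, and put
$$
B'=B[x],\qquad z=dx .
$$
Note that $P$ is semifree over both $B$ and $B'$.

If $n$ is even, then $x$ is a cycle in $k\otimes_BP$. We say that $x$ is of the *second kind* if it is a boundary there, and of the *first kind* otherwise. Define
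$$
w(x)=\begin{cases}
n& x\text{ odd},\\
1-n& x\text{ even, of the first kind},\\
-1-n& x\text{ even, of the second kind}.
\end{cases}
$$

Put $\Omega=\operatorname{Hom}_B(B',B)$. For every dg $B'$-module $M$, adjunction gives
$$
\operatorname{RHom}_{B'}(M,\Omega)\simeq\operatorname{RHom}_B(M,B).
$$

**Lemma 5.1.** *Suppose that $H_i\operatorname{RHom}_{B'}(k,B')=0$ for $i\gg0$. In the derived category of $B'$, there is a morphism between $B'$ and $\Sigma^{w(x)}\Omega$ that becomes an isomorphism under $\operatorname{RHom}_{B'}(k,-)$. It goes from $B'$ to $\Sigma^{w(x)}\Omega$ unless $x$ is of the second kind.*

*Proof.* We treat the three cases separately.

**Odd variables.** Taking the coefficient of $x$ gives a map $B'\to\Sigma^nB$. Its adjoint $B'\to\Sigma^n\Omega$ is an isomorphism.

**Variables of the first kind.** The connecting morphism of (2.1) gives a morphism
$$
\operatorname{tr}:B'\to\Sigma^{1-n}B
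$$
in the derived category of $B$. We show that its adjoint has the required property.

Put $\mathcal C=\operatorname{Hom}_B(P,B')$. We first prove that $H(\mathcal C)$ is bounded above.

Since $x$ is not a boundary in $k\otimes_BP$, there is a $B$-linear chain map $P\to k$ of degree $-n$ sending $x$ to $1$. Lift it through $\epsilon$ to a $B$-linear chain map $\beta:P\to P$. The commutator $\beta x-x\beta$ is a chain map, because $\beta$ commutes with $z$. It induces the identity on $H(P)=k$, so it is $B$-linearly homotopic to the identity.

Consider the semifree $B'$-module
$$
Q=B'\otimes_BP=P[\xi],\qquad\xi=x\otimes1-1\otimes x .
$$
The element $\xi$ is a cycle, so $H(Q)=k[\xi]$. The $B'$-linear chain map $\beta'=1\otimes\beta$ satisfies $[\beta',\xi]=-1$ on homology. It therefore acts on $k[\xi]$ as $-d/d\xi$. Composing its powers with the augmentation $Q\to k$ gives a quasi-isomorphism of dg $B'$-modules
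$$
Q\longrightarrow\bigoplus_{j\ge0}\Sigma^{jn}k .
$$
It follows that
$$
\mathcal C=\operatorname{Hom}_{B'}(Q,B')\simeq\prod_{j\ge0}\Sigma^{-jn}\operatorname{RHom}_{B'}(k,B'),
$$
whose homology is bounded above by hypothesis.

Now define operators on $\mathcal C$ by
$$
\Xi(\phi)=x\phi-\phi x,\qquad\Delta(\phi)=\frac{\partial}{\partial x}\circ\phi .
$$
They are chain maps of degrees $n$ and $-n$, and $[\Delta,\Xi]=1$. Since the underlying graded module of $P$ is free over $B'$, we have exact sequences
$$
0\to\operatorname{Hom}_{B'}(P,B')\to\mathcal C\xrightarrow{\ \Xi\ }\Sigma^{-n}\mathcal C\to0,
$$
$$
0\to\operatorname{Hom}_B(P,B)\to\mathcal C\xrightarrow{\ \Delta\ }\Sigma^n\mathcal C\to0 .
$$

The operator $\Xi$ raises degree, so it is locally nilpotent on $H(\mathcal C)$. Kashiwara's lemma for the Weyl algebra says that a $\mathbb Q$-vector space with $[\Delta,\Xi]=1$ and $\Xi$ locally nilpotent is isomorphic to $\mathbb Q[\Delta]\otimes\ker\Xi$. Hence, on $H(\mathcal C)$, the operator $\Xi$ is surjective, $\Delta$ is injective, and $\ker\Xi\to\operatorname{coker}\Delta$ is bijective.

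The two exact sequences now give isomorphisms, the last of degree $n-1$:
$$
H\operatorname{Hom}_{B'}(P,B')\cong\ker\Xi\cong\operatorname{coker}\Delta\cong H\operatorname{Hom}_B(P,B).
$$
Their composite is restriction of scalars followed by $\operatorname{tr}$. This is the map induced by the adjoint of $\operatorname{tr}$.

**Variables of the second kind.** For a bounded below dg $B$-module $M$, define a dg $B'$-module $M^\flat$ by
$$
(M^\flat)_i=\prod_{j\in\mathbb Z}x^jM_{i-jn},\qquad d(x^jm)=x^j\,dm+jx^{j-1}zm .
$$
This construction is exact in $M$.

Taking the coefficient of $x^{-1}$ is a $B$-linear chain map $B^\flat\to\Sigma^{-n}B$. Its adjoint fits into an exact sequence
$$
0\to B'\to B^\flat\to\Sigma^{-n}\Omega\to0 .
$$
We take the connecting morphism $\Sigma^{-n-1}\Omega\to B'$. It remains to prove that $\Phi(B)$ is acyclic, where $\Phi$ is the exact functor
$$
\Phi(M)=\operatorname{Hom}_{B'}(P,M^\flat).
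$$

First let $M$ be a $k$-vector space in one degree. Then
$$
\Phi(M)=\operatorname{Hom}_{k[x]}(k\otimes_BP,\,M[x^{\pm1}]).
$$
This is a dg module over $k\otimes_BP$ on which the boundary $x$ acts invertibly. Hence it is acyclic.

Next suppose that $\mathfrak mH(M)=0$. Writing $Z_i(M)$ for the cycles of degree $i$, consider the dg submodules
$$
F_i=Z_i(M)\oplus M_{>i},\qquad F'_i=d(M_{i+1})\oplus M_{>i}.
$$
The quotient $F_i/F_i'$ is the vector space $H_i(M)$, so $\Phi(F_i/F_i')$ is acyclic. The quotient $F'_i/F_{i+1}$ is bounded, acyclic and killed by $z$. Thus $(F'_i/F_{i+1})^\flat$ is acyclic, and so is $\Phi(F'_i/F_{i+1})$.

It follows that $\Phi(M/F_i)$ is acyclic for all $i$. The complex $\Phi(M)=\varprojlim\Phi(M/F_i)$ is the limit of a surjective tower of acyclic complexes, so it is acyclic.

Finally let $K$ be the Koszul complex on generators of $\mathfrak m$. By the previous case, $K\otimes_R\Phi(B)=\Phi(K\otimes_RB)$ is acyclic. The homology of $\Phi(B)$ is killed by $\mathfrak m$. Remove the Koszul variables one at a time. At each step the corresponding generator acts on homology both bijectively and nilpotently, so that homology vanishes. Hence $\Phi(B)$ is acyclic. ∎

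**Lemma 5.2.** *The morphism of Lemma 5.1 also becomes an isomorphism under $\operatorname{RHom}_{B'}(S,-)$.*

*Proof.* Let $E$ be the cone of the resulting morphism of complexes of $S$-modules. By adjunction, $\operatorname{RHom}_S(k,E)=0$. The Koszul complex $K$ on generators of the maximal ideal of $S$ has homology of finite length. Hence $\operatorname{RHom}_S(K,E)=0$, and therefore $K\otimes_SE$ is acyclic.

Both $\operatorname{RHom}_{B'}(S,B')$ and $\operatorname{RHom}_B(S,B)$ are represented by complexes whose terms are products of finite $R$-modules. Since $R$ is complete, they are derived $\mathfrak m$-complete, and so is $E$. A derived complete complex whose Koszul complex is acyclic is zero, by the derived Nakayama lemma. ∎

**Proof of Theorem C.** Start with $\operatorname{RHom}_G(S,G)\simeq S$ and remove the variables in reverse order. If $\operatorname{RHom}_{B'}(S,B')$ is a shift of $S$, then $\operatorname{RHom}_{B'}(k,B')$ is a shift of $\operatorname{RHom}_S(k,S)$. Its homology is thus bounded above, and the two lemmas give
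$$
\operatorname{RHom}_{B'}(S,B')\simeq\Sigma^{w(x)}\operatorname{RHom}_B(S,B). \tag{5.1}
$$

By induction we reach $\operatorname{RHom}_R(S,R)\simeq\Sigma^{-g}S$, where
$$
g=\sum_{x\in X}w(x)=\sum_{j\ge1}(2j-1)(e_{2j-1}-e_{2j})-2\nu \tag{5.2}
$$
and $\nu$ is the number of variables of the second kind. In particular, $g$ is the grade of $I$.

Applying $\operatorname{RHom}_S(k,-)$ gives $\operatorname{Ext}_R^{i+g}(k,R)\cong\operatorname{Ext}_S^i(k,S)$. The depth formula and the Gorenstein assertion follow. ∎

## 6. Proof of Theorem D

We may again assume that $R$ is complete, and we keep the notation of Section 5. We are free to choose the order of the variables within $X_2$.

**Proposition 6.1.** *Suppose that the first $\rho$ variables $x_1,\dots,x_\rho$ of $X_2$ are of the first kind. Then $\rho\le e_1-g$. If equality holds, then $\operatorname{pd}_SL_{S/R}\le2$.*

*Proof.* Put
$$
T=R[X_1,x_1,\dots,x_\rho],\qquad\delta=e_1-g-\rho .
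$$
Then $H_0(T)=S$, and (5.1) gives $\operatorname{RHom}_T(S,T)\simeq\Sigma^\delta S$.

No variable of $T$ is of the second kind. The morphisms of Lemma 5.1 can therefore be composed, using adjunction. They give a morphism
$$
T\longrightarrow T^*:=\Sigma^{\delta+g}\operatorname{Hom}_R(T,R)
$$
in the derived category of $T$. By Lemma 5.2 it becomes an isomorphism under $\operatorname{RHom}_T(S,-)$.

Let $J=\ker(T\to S)$. Its homology is killed by $I$ and lies in positive degrees. Since $I$ has grade $g$, we have $\operatorname{Ext}_R^i(J,R)=0$ for $i\le g$. Hence $\operatorname{Ext}_R^g(S,R)\to\operatorname{Ext}_R^g(T,R)$ is bijective. In other words, the map $\operatorname{RHom}_T(S,T^*)\to T^*$ induced by $T\to S$ is bijective on $H_\delta$.

By naturality, the composite
$$
S\cong H_\delta\operatorname{RHom}_T(S,T)\longrightarrow H_\delta(T)\longrightarrow H_\delta(T^*)
$$
is bijective. Thus $H_\delta(T)\neq0$, and so $\delta\ge0$.

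If $\delta=0$, the first arrow is a split injection $S\to S$, hence an isomorphism. The identity of $T$ then factors through $T\to S$ in the derived category of $T$. Therefore $H(T)=S$. So $T$ is a resolution of $S$ with variables in degrees one and two, and (F1) gives the conclusion. ∎

**Proof of Theorem D(1).** Consider the Jacobi–Zariski sequence, with coefficients in $k$:
$$
D_2(S|R)\xrightarrow{\alpha}D_2(k|R)\to D_2(k|S)\to D_1(S|R)\to D_1(k|R)\to D_1(k|S)\to0 .
$$
Let $\rho$ be the rank of $\alpha$. Counting dimensions and using the depth formula of Theorem C gives
$$
e_1-g-\rho=\operatorname{def}S-\operatorname{def}R .
$$

Order $X_2$ so that $\alpha(x_1),\dots,\alpha(x_\rho)$ are linearly independent. By (F1), $\alpha$ is induced by the inclusion $G\subseteq P$ on linear parts. If some $x_i$ with $i\le\rho$ were of the second kind, taking linear parts would place $\alpha(x_i)$ in the span of $\alpha(x_1),\dots,\alpha(x_{i-1})$. So these variables are all of the first kind, and Proposition 6.1 applies. ∎

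**Proof of Theorem D(2).** By Theorem A(1), $e_n=0$ for $n\ge7$. Theorem 4.1 with $N=4$ then gives $e_5=e_6$.

By Theorem C, the ideal $I_{\mathfrak p}$ has grade $g$. It is a quasi-complete intersection ideal. The grade of such an ideal is its minimal number of generators minus the rank of its first Koszul homology [AHS, §1]. This is minus the Euler characteristic of its cotangent complex. The Euler characteristic of $L_{S/R}$ is the same at every prime, so
$$
g=e_1-e_2+e_3-e_4 .
$$

Order $X_2$ by repeatedly choosing a variable of the first kind for as long as this is possible. Suppose that $\rho$ variables are chosen. The remaining variables of $X_2$ are of the second kind, since a boundary in $k\otimes_BP$ stays a boundary when $B$ is enlarged. Thus $\rho\ge e_2-\nu$.

Comparing the formula for $g$ with (5.2) gives $\nu=e_3-e_4$. Hence
$$
\rho\ge e_2-e_3+e_4=e_1-g ,
$$
and Proposition 6.1 gives the conclusion.

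If $S$ is reduced, it is a field at each minimal prime $\mathfrak p$, and $a(\mathfrak p)\le2$ there by [A2]. ∎
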